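\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\dra}{\dashrightarrow}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
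\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[An algebraization lemma and $\delta$-invariants]{An Algebraization Lemma And $\delta$-Invariants Of Polarized Endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Buium's problem of deciding when a dynamical system has a non-trivial quotient in $\delta$-geometry, for polarized endomorphisms of projective varieties of any dimension. Over a number field, a non-constant $\delta$-invariant exists at one good prime if and only if one exists at almost all primes. This happens exactly when the endomorphism has a factor which is a finite quotient of an affine map of a semiabelian variety. The passage from $p$-adic to algebraic geometry rests on an algebraization lemma for invariant subbundles.
\end{abstract}

\maketitle

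\section{Introduction}

Fix a prime $p$. Put $k=\overline{\FF}_p$, $R=W(k)$ and $F=R[1/p]$, and let $\phi$ be the Frobenius automorphism of $R$. The Fermat quotient of $a\in R$ is $\delta a=(\phi(a)-a^p)/p$. Following Buium \cite{Bu1,Bu2}, a {\it $\delta$-function} on a smooth affine $R$-scheme $U$ is a map $U(R)\to R$ given by a restricted power series in $x,\delta x,\dots,\delta^rx$, for some $r$, where $x$ is a tuple of affine coordinates.

A {\it polarized system} over a field is a triple $(X,L,f)$ consisting of a geometrically integral projective variety $X$ of dimension $n\geq1$, an ample line bundle $L$, and a morphism $f\colon X\to X$ with $f^*L\cong L^q$ for some $q\geq2$. A {\it good model} of a polarized system over $F$ is an extension of these data to $R$ such that $X$ is flat and projective, $L$ is relatively ample, the special fibre $X_k$ is integral, and $f$ is separable on $X_k$. The last condition is automatic if $p\nmid q$. For instance, $n+1$ forms of degree $q$ prime to $p$, with unit resultant, define a good model on $\PP^n_R$.

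A {\it $\delta$-invariant} of a good model is a quotient $\Phi$ of two $\delta$-functions, on some smooth affine open subset of $X$ meeting $X_k$, such that
\[
\Phi\circ f=\Phi .
\]
A rational function with this property is always constant, but a $\delta$-invariant need not be. In Buium's language, a non-constant $\delta$-invariant makes the quotient of $X$ by $f$ non-trivial in $\delta$-geometry. His $\delta$-Fano condition provides one, as the ratio of two invariant forms of the same weight.

The guiding problem of the monograph \cite{Bu2} is to determine which dynamical systems, and more generally which correspondences, have such invariants; see also \cite{Bu4}. For curves, Buium predicted that the answer is governed by complex uniformization. He constructed $\delta$-invariants for power, Chebyshev and Latt\`es maps, and obtained converse theorems on $\PP^1$ by classifying the rational functions that have a semi-invariant differential form modulo almost every prime \cite{Bu2,Bu3}. Saha \cite{Sa} studied such forms for certain correspondences of curves. In higher dimension, Buium and Vasiu \cite{BV} constructed $\delta$-invariants of Hecke correspondences on Siegel varieties, but we know of no converse theorem. Here we solve the problem for polarized systems of every dimension.

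\begin{defn}\label{flat}
A {\it flat factor} of a polarized system consists of the following data over an algebraic closure of the ground field:
\begin{itemize}
\item a semiabelian variety $A\neq0$ and a finite group $\Gamma$ of automorphisms of the variety $A$;
\item a map $g\colon A\to A$ which is an isogeny followed by a translation, and satisfies $g\Gamma=\Gamma g$;
\item a dominant rational map $\pi\colon X\dra A/\Gamma$ with $\pi\circ f=\bar g\circ\pi$, where $\bar g$ is induced by $g$.
\end{itemize}
\end{defn}

By a {\it prime} of a number field $F_0$ we mean an embedding $F_0\to F$, for some $p$. Spreading out a polarized system over $F_0$ gives good models at almost all primes, that is, outside finitely many $p$.

\begin{thm}\label{main}
For a polarized system over a number field, the following are equivalent.
\begin{enumerate}
\item At some prime, it has a good model with a non-constant $\delta$-invariant.
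\item At almost all primes, it has a good model with a non-constant $\delta$-invariant.
\item It has a flat factor.
\end{enumerate}
\end{thm}

A single prime suffices in (1), and neither the order of the invariant nor its domain of definition is restricted. In (3) one cannot ask for $\dim A=n$, as the product of a Latt\`es map with an arbitrary rational function of the same degree shows.

The main implication is (1)$\Rightarrow$(3), and the map $f(x)=x^2$, with $p$ odd, shows how it works. Write $x_j=\phi^j(x)$. The $\delta$-function $\log(x_1/x_0^p)$ is doubled by $f$, so that
\[
\Phi=\frac{\log(x_2/x_1^p)}{\log(x_1/x_0^p)}
\]
is a $\delta$-invariant. We wish to recover the multiplicative group from $\Phi$. Regard $x_0,x_1,x_2$ as independent variables, and look for the vector fields $\xi_0(x_0)+\xi_1(x_1)+\xi_2(x_2)$, with separated variables, that kill $\Phi$. Their first components are the fields
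\[
\xi_0=(a\log x+b)\,x\frac{d}{dx}.
\]
These are the solutions of a linear differential equation which no longer involves $p$ and has rational coefficients. Its monodromy detects the class of $dx/x$.

In general the same recipe attaches to $\Phi$ a finite-dimensional Lie algebra with an $f$-invariant connection. A priori this object is only $p$-adic analytic, and it is defined only over an open subset of the special fibre. Our algebraization lemma shows that invariance under $f$ forces it to be algebraic, so that it can be studied over $\C$. There we use a repelling periodic point and a theorem of Cadorel, Deng and Yamanoi \cite{CDY} to show that its monodromy is virtually nilpotent. This yields an $f$-stable piece of the first cohomology of a finite cover of an open subset of $X$, and the flat factor comes from the Albanese map. The principle that a map preserving a differential system should come from a group is in the spirit of Casale's work on rational functions \cite{Ca}.

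The algebraization lemma is proved in \S\ref{alg}. In \S\ref{back} we recall arithmetic jet spaces, state the results that we take from the literature, and prove the lemmas needed over $\C$. Theorem \ref{main} is proved in \S\ref{proof}, along with a criterion for endomorphisms of $\PP^n$.

\section{The Algebraization Lemma}\label{alg}

Let $(X,L,f)$ be a good model. The morphism $f$ is finite, since $f^*L$ is ample. Let $\eta$ be the generic point of $X_k$, and let $\cO$ be the local ring of $X$ at $\eta$. It is a discrete valuation ring with uniformizer $p$, and $f^*\colon\cO\to\cO$ is finite \'etale. Write $K$ for its fraction field, and $\hat\cO$, $\hat K$ for the completions.

\begin{lemma}[The Algebraization Lemma]\label{algebraization}
Let $E$ be a finite free $\cO$-module, and let $\rho\colon E\to E$ be an $f^*$-semilinear map whose linearization is bijective. Every subspace $W\subset E\otimes\hat K$ with $\rho(W)\subset W$ is defined over $K$.
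\end{lemma}

\begin{proof}
Passing to an exterior power, we may assume that $E=\cO^N$ and that $W$ is spanned by a vector $v\in\hat\cO^N$ which is non-zero modulo $p$. Write $\rho=Bf^*$ with $B\in\GL_N(\cO)$. Then $f^*v$ is a unit multiple of $B^{-1}v$.

Choose a generator of the stalk $L_\eta$, and use it to regard sections of $L^m$ as elements of $\cO$. Call $s\in H^0(X,L^m)^N$, with $m\geq0$, a {\it $\nu$-approximation of degree $m$} if
\[
s\equiv uv\pmod{p^\nu}\qquad\text{for some }u\in\cO^\times .
\]
As $L$ is ample, finitely many elements of $\cO$ can be written as quotients of sections of a power of $L$, with a common denominator that is a unit at $\eta$. Hence $\nu$-approximations exist for all $\nu$. We claim that their least degree is bounded independently of $\nu$.

For the same reason, some unit multiple $B'$ of $B^{-1}$ has its entries in $H^0(X,L^{c_0})$, for some $c_0$. Choose $c_1$ such that $\mathcal{H}om(f_*\cO_X,L^{c_1})$ and all the $L^j$ with $j\geq c_1$ are globally generated. Let $s$ be a $\nu$-approximation of degree $m$. Multiply $B's$ by a section of a suitable $L^j$, with $c_1\leq j<c_1+q$, which is a unit at $\eta$. We obtain
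\[
s'\in H^0(X,L^{qm'})^N=H^0(X,L^{m'}\otimes f_*\cO_X)^N,\qquad s'\equiv u'f^*v\pmod{p^\nu},
\]
where $u'\in\cO^\times$ and $qm'=m+c_0+j$. The stalk of $f_*\cO_X$ at $\eta$ is the ring $\cO$, viewed as a free module over itself through $f^*$. The element $u'$ of this module is non-zero modulo $p$. So there is a map $\lambda\colon f_*\cO_X\to L^{c_1}$ for which $\lambda(u')$ is a unit. Since $\lambda(u'f^*a)=\lambda(u')a$ for $a\in\cO$, we get
\[
\lambda(s')\equiv\lambda(u')v\pmod{p^\nu}.
\]
Thus $\lambda(s')$ is a $\nu$-approximation of degree $m'+c_1\leq m/2+c$, where $c=c_0+2c_1+1$. The least degree is therefore at most $2c$, as claimed.

It follows that one degree $m$ serves for infinitely many $\nu$, and hence for all $\nu$. Consider the finite free $R$-module $H=H^0(X,L^m)^N$ and the map $H\to\hat\cO^N/\hat\cO v$. A $\nu$-approximation lies outside $pH$, while its image is divisible by $p^\nu$. All norms on $H[1/p]$ are equivalent, so the map cannot be injective. A non-zero element of its kernel spans $W$.
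\end{proof}

\begin{rem}
For $f(x)=x^q$, the maps $\lambda$ play the role of the section operators in the theory of Mahler equations. Degree bounds for rational solutions of such equations over a field are well known; see \cite{CDDM}. What matters here is that the bound holds modulo $p^\nu$, uniformly in $\nu$.
\end{rem}

\section{$\delta$-functions and polarized endomorphisms}\label{back}

\subsection{Jet spaces and $\delta$-functions}\label{jets}
Our references are \cite{Bu1,Bu2}, and \cite{Bo} for the relation with Witt vectors. The rigid analytic point of view is also used in \cite{DS}.

Let $U$ be a smooth affine $R$-scheme with integral special fibre and \'etale coordinates $x\colon U\to\A^n$. The $\delta$-functions of order $r$ on $U$ form the domain
\[
\cO^r(U)=\cO(U)[\delta x,\dots,\delta^rx]^\wedge ,
\]
whose formal spectrum is the jet space $J^r(U)$. This construction is functorial, commutes with \'etale base change, and preserves smoothness of morphisms.

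For $0\leq j\leq r$, let $U_j$ be the twist of $U$ by $\phi^j$. The map $\phi^j\colon\cO(U)\to\cO^r(U)$ defines an $R$-morphism $\pi_j\colon J^r(U)\to\hat U_j$. Modulo $p$, it is $\pi_0$ followed by the $j$-th power of Frobenius. For a morphism $f$, with twists $f_j$, we have
\begin{equation}\label{product}
\pi_j\circ J^r(f)=f_j\circ\pi_j .
\end{equation}
The space $J^r(\A^1)$ is the formal ring scheme of Witt vectors of length $r+1$, and the $\pi_j$ are then the ghost components.

Let $\cJ$ and $\cU_j$ be the rigid generic fibres of $J^r(U)$ and $\hat U_j$. The tuple $x_j=\phi^j(x)$ equals $p^j\delta^jx$ plus a polynomial in $x,\dots,\delta^{j-1}x$. Hence $x_0,\dots,x_r$ are \'etale coordinates on the smooth, geometrically connected affinoid $\cJ$. We denote the dual derivations by $\partial_{j,a}$, for $1\leq a\leq n$.

\begin{lemma}\label{descent}
A meromorphic function $\Psi$ on $\cJ$ which is killed by all the $\partial_{j,a}$ with $j\neq i$ is the pull-back by $\pi_i$ of a meromorphic function on $\cU_i$.
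\end{lemma}

\begin{proof}
We first show that the geometric fibres of the smooth map $\pi_i\colon\cJ\to\cU_i$ are connected. The map $J^r(U)\to\hat U_i\times_{\hat\A^n}J^r(\A^n)$ defined by $\pi_i$ is \'etale. It is an isomorphism modulo $p$, because the relative Frobenius of an \'etale morphism is an isomorphism. It is thus an isomorphism, and we are reduced to $U=\A^1$. Here the fibres are cosets of the kernel of a ghost component. This kernel is an ideal, and any of its points $w$ is joined to $0$ by the disc $\{[t]w:|t|\leq1\}$, where $[t]$ is the Teichm\"uller lift. So the fibres are connected.

Write $\Psi=a/b$. It is constant on each fibre on which $b$ does not vanish identically. By giving suitable constant values to $\delta x,\dots,\delta^rx$, we find a section $s$ of $\pi_0$ with $s^*b\neq0$. The map $\pi_i\circ s$ lifts a power of Frobenius, so it is finite and flat of degree $p^{in}$. Let $\Psi'$ be $p^{-in}$ times the trace of $s^*\Psi$ under this map. At a point where the norm of $s^*b$ is non-zero, the value of $\Psi'$ is the constant value of $\Psi$ on the fibre. Hence $\Psi=\pi_i^*\Psi'$.
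\end{proof}

\subsection{Periodic points and entire curves}
Apart from classical results, we use the following three theorems.

\begin{thm}[Hrushovski; see \cite{Va}]\label{hru}
Let $U$ be a geometrically irreducible variety over a finite field, with Frobenius endomorphism $\Fr$. Let $f\colon U'\to U$ be a dominant morphism defined on a dense open subset $U'\subset U$. For all large $N$ there is a geometric point $y$ of $U'$ with $f(y)=\Fr^N(y)$.
\end{thm}

If $U'$ and $f$ are defined over the same finite field, then $f$ commutes with $\Fr$. So $y$ is periodic and its whole orbit lies in $U'$. This observation is used in \cite{Am}.

\begin{thm}[\cite{Gu,DNT}]\label{repelling}
For a polarized system over $\C$, the repelling periodic points in the smooth locus of $X$ are Zariski dense.
\end{thm}

Indeed, the dynamical degrees of $f$ are $1,q,\dots,q^n$, so the topological degree is dominant. On a resolution of $X$, the repelling periodic points are then equidistributed for a measure that gives no mass to proper subvarieties.

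\begin{thm}[Cadorel--Deng--Yamanoi \cite{CDY}]\label{cdy}
Let $U$ be a smooth complex quasi-projective variety which admits a holomorphic map $\C\to U$ with Zariski dense image. Every representation $\pi_1(U)\to\GL_N(\C)$ has virtually nilpotent image.
\end{thm}

This is proved in \cite{CDY} for the larger class of $h$-special varieties.

\subsection{Some notation and three lemmas}\label{complex}
In this subsection $(X,L,f)$ is a polarized system over $\C$, with $X$ normal, and $K=\C(X)$. For a Weil divisor $D$ put $\deg D=D\cdot L^{n-1}$. The projection formula gives
\begin{equation}\label{degree}
\deg f^*D=q\deg D .
\end{equation}

\begin{defn}
A {\it lift} is a finite Galois extension $K'/K$, together with an extension of $f^*$ to an endomorphism of $K'$, such that $K'=K\cdot f^*K'$.
\end{defn}

Given a lift, we write $\Gamma=\Gal(K'/K)$, $X'$ for the normalization of $X$ in $K'$, and $f'$ for the induced endomorphism of $X'$. Restriction to $f^*K'$ defines an injective, hence bijective, homomorphism $\theta\colon\Gamma\to\Gamma$ with $\gamma f^*=f^*\theta(\gamma)$. In particular, $f^*$ commutes with taking the product of all the $\Gamma$-conjugates.

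\begin{lemma}\label{nolinear}
Let $K'$ be a lift.
\begin{enumerate}
\item[(a)] If $h\in\PP^N(K')$ satisfies $f^*h=\Lambda h$ with $\Lambda\in\GL_{N+1}(\C)$, then $h\in\PP^N(\C)$.
\item[(b)] No non-zero $\omega\in\Omega^1_{K'/\C}$ satisfies $f^*\omega=\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The coefficients of the form $\prod_\gamma\big(\sum_a\gamma(h_a)Z_a\big)$ define a $K$-point of a projective space which satisfies an equation of the same kind. If that point is constant, then so is $h$. We may therefore take $K'=K$. Scale $h$ so that one coordinate is $1$, and consider the effective divisor $D=-\min_a\mathrm{div}(h_a)$. The equation shows that $f^*D$ is linearly equivalent to $D$. By (\ref{degree}) we get $D=0$, so the $h_a$ are constant.

(b) Otherwise $\prod_\gamma\gamma\omega$ is a non-zero $f$-invariant rational symmetric differential on $X$. By Theorem \ref{repelling} it is regular and non-zero at some repelling periodic point. But no positive symmetric power of an expanding linear map has the eigenvalue $1$.
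\end{proof}

\begin{lemma}\label{nilpotent}
Let $V$ be a finite-dimensional $K$-vector space with an integrable connection, and assume that $f^*V\cong V$. Then $V$ has regular singularities, and its monodromy group is virtually nilpotent.
\end{lemma}

\begin{proof}
For a prime divisor $D$ of $X$, let $\kappa(D)\in\Q_{\geq0}$ be the Poincar\'e--Katz rank of $V$ along $D$. It is zero for almost all $D$, and pull-back multiplies it by the ramification index. So $Z=\sum\kappa(D)D$ satisfies $f^*Z=Z$, and $Z=0$ by (\ref{degree}). Regularity can be tested along the boundary divisors of one normal compactification \cite[II.4.1]{De1}. Hence $V$ is regular.

Let $U$ be a smooth dense open subset on which $V$ defines a local system $\mathbb V$. Take a repelling periodic point $y\in U$, fixed by an iterate $g$ of $f$. Apply the Poincar\'e--Dulac theorem \cite[Appendix]{RR} to the local inverse of $g$. It gives a polynomial automorphism $P$ of $\C^n$, with $P^{-m}\to0$ locally uniformly, and a germ of biholomorphism $\sigma\colon(\C^n,0)\to(X,y)$ with $\sigma P=g\sigma$. The formula
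\[
\sigma=g^m\circ\sigma\circ P^{-m}
\]
extends $\sigma$ to a holomorphic map $\C^n\to X$ with discrete fibres. On a given ball, and for large $m$, the map $\sigma P^{-m}$ is an open embedding into a neighbourhood of $y$ on which $\mathbb V$ is trivial. Moreover $(g^m)^*\mathbb V\cong\mathbb V$ on a dense Zariski open set. It follows that $\sigma^*\mathbb V$ has trivial monodromy on $\sigma^{-1}(U)$.

By Selberg's lemma, the monodromy group has a torsion-free subgroup of finite index. Let $U^1\to U$ be the corresponding cover, and $X^1$ the normalization of $X$ in it. Over $U$ the map $\sigma$ lifts to $U^1$. By Riemann's extension theorem the lift extends to $\sigma^1\colon\C^n\to X^1$, again with discrete fibres. Remove from $X^1$ its singular locus and the boundary divisors around which $\mathbb V$ has non-trivial monodromy. We obtain a smooth variety $U^2$ to which $\mathbb V$ extends.

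We claim that $S=(\sigma^1)^{-1}(X^1-U^2)$ has codimension at least $2$. If not, since the fibres are discrete, a hypersurface in $S$ maps locally onto an open piece of a removed divisor $D$. A small loop around that hypersurface maps to a positive power of a loop around $D$. The monodromy around $D$ is then torsion, hence trivial, which is a contradiction.

By interpolation, choose a holomorphic map $c\colon\C\to\C^n$ with dense image. The set of differences $s-c(t)$, with $s\in S$ and $t\in\C$, has measure zero. For $w$ outside it, $\sigma^1\circ(c+w)$ is a Zariski dense entire curve in $U^2$. Theorem \ref{cdy} finishes the proof.
\end{proof}

For a lift $K'$, put $H^1(K',\Z)=\varinjlim H^1(U',\Z)$, where $U'$ runs over the smooth dense open subsets of $X'$, and define $H^1(K',\C)$ likewise. The transition maps are injective morphisms of mixed Hodge structures with torsion-free cokernels. Both $\Gamma$ and $f^*$ act on the limit, and $f^*$ is injective by a transfer argument.

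\begin{lemma}\label{albanese}
Suppose that $H^1(K',\C)$ has a non-zero finite-dimensional subspace $H$ stable under $\Gamma$ and $f^*$. Then there are a semiabelian variety $A\neq0$ and a dominant rational map $a\colon X'\dra A$ with $a\circ f'=g\circ a$, where $g$ is an isogeny followed by a translation. This map descends to a flat factor of $(X,L,f)$.
\end{lemma}

\begin{proof}
The smallest rational mixed Hodge substructure whose complexification contains $H$ lies in some $H^1(U',\Q)$, and it is stable under $\Gamma$ and $f^*$. So is its lattice $H_\Z$ of integral classes. By \cite[\S10.1]{De2}, there is a quotient $A$ of the semiabelian Albanese variety of $U'$ such that $a\colon U'\to A$ identifies $H^1(A,\Z)$ with $H_\Z$. By the same reference, the action of $f^*$ on $H_\Z$ comes from an isogeny $\alpha$ of $A$. The map $a\circ f'-\alpha\circ a$ is zero on $H^1$, so it is constant. This gives $g$. In the same way, each element of $\Gamma$ induces an automorphism of the variety $A$.

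The generic image of $da$ is a subspace $W\subset\Lie(A)\otimes K'$ with $f^*W=d\alpha(W)$. Lemma \ref{nolinear}(a), applied to Pl\"ucker coordinates, shows that $W$ is defined over $\C$. If $W$ were a proper subspace, a non-zero invariant form on $A$ would pull back to zero. This is impossible, because invariant forms inject into $H^1(A,\C)$. Hence $a$ is dominant.

Therefore $\Gamma$ acts on $A$, and the relation $f'\Gamma=\Gamma f'$ passes to $A$. The inclusion $\C(A)^\Gamma\subset K$ is the required flat factor.
\end{proof}

\section{$\delta$-invariants and flat factors}\label{proof}

We prove the following local statement, in which no number field is involved.

\begin{thm}\label{local}
If a good model over $R$ has a non-constant $\delta$-invariant, then its generic fibre has a flat factor.
\end{thm}

The proof also gives a necessary condition that can be read off the critical locus.

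\begin{cor}\label{critical}
Let $f$ be an endomorphism of $\PP^n_R$ of degree $q\geq2$ with separable reduction. If no geometric irreducible component of the critical divisor of $f_F$ is preperiodic, then every $\delta$-invariant of $f$ is constant.
\end{cor}

We note that the existence of a flat factor is insensitive to extension of the ground field. Indeed, the data of Definition \ref{flat} over a larger field spread out over a finitely generated algebra, and can be specialized at a general closed point. In particular we may twist by powers of $\phi$, and we may embed $F$ in $\C$. For the same reason, Theorem \ref{local} gives the implication (1)$\Rightarrow$(3) of Theorem \ref{main}.

\subsection{Proof of the Theorem}
Let $\Phi$ be a non-constant $\delta$-invariant of order $r$. Let $M$ be the union of the fraction fields of the rings $\cO^r(U)$, as $U$ runs over small affine neighbourhoods of $\eta$. We fix \'etale coordinates near $\eta$ and use the notation of \S\ref{jets}. The map $J^r(f)$ induces an endomorphism $f^*$ of $M$ which fixes $\Phi$. Choose $i$ such that $\partial_{i,a}\Phi\neq0$ for some $a$. Let $\cO_i$ and $K_i$ be the rings of \S\ref{alg} for the twisted model $(X_i,L_i,f_i)$. We embed $K_i$ in $M$ by $\pi_i$.

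Let $t_0,\dots,t_r$ be $n$-tuples of variables, and let
\[
\tau\colon M\to M[[t_0,\dots,t_r]],\qquad\tau(\Psi)=\sum_\alpha\partial^\alpha\Psi\,\frac{t^\alpha}{\alpha!}
\]
be the Taylor expansion. Let $\fv_j=\bigoplus_aM[[t_j]]\,\partial/\partial t_{j,a}$ be the $M$-Lie algebra of formal vector fields in $t_j$. Define
\[
\fs=\{\xi\in\fv_0\oplus\dots\oplus\fv_r:\ \xi\,\tau(\Phi)=0\}.
\]
Let $\fa$ be the projection of $\fs$ to $\fv_i$, and put $\fb=\fs\cap\fv_i$. Then $\fa$ is a Lie algebra and $\fb$ is an ideal in it.

\begin{lemma}\label{finite}
The quotient $\fa/\fb$ is finite-dimensional over $M$.
\end{lemma}

\begin{proof}
Write $\tau(\Phi)=\sum_\alpha\Phi_\alpha(t_i)\,(t')^\alpha$, where $t'=(t_j)_{j\neq i}$. Since $M[[t_i]]$ is Noetherian, there is an $m$ such that the $d\Phi_\alpha$ with $|\alpha|\leq m$ generate the same module as all the $d\Phi_\alpha$. So $\fb$ is the kernel of the map
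\[
\xi_i\mapsto(\xi_i\Phi_\alpha)_{|\alpha|\leq m}
\]
on $\fa$. For $\xi\in\fs$ we have $\xi_i\tau(\Phi)=-\sum_{j\neq i}\xi_j\tau(\Phi)$. Comparing coefficients of $(t')^\alpha$, we see that $\xi_i\Phi_\alpha$ is an $M$-linear combination of the $\Phi_\beta$ with $|\beta|\leq|\alpha|+1$. Hence the map has finite rank.
\end{proof}

The space $\fs$ is cut out by linear equations, each involving finitely many coefficients of $\xi$. It is therefore linearly compact, and $\fa$, $\fb$ are closed in $\fv_i$. Thus they are the inverse limits of their images $\fa_m$, $\fb_m$ in
\[
\fv_i/(t_i)^{m+1}\fv_i=E_m\otimes_{\cO_i}M,
\]
where $E_m$ is the free $\cO_i$-module of $m$-jets of vector fields on $X_i$. A linear form on $E_m\otimes M$ kills $\fa_m$ exactly when it is a finite linear combination of the equations of $\fs$. In particular, the formation of $\fa_m$ commutes with extension of the field of coefficients.

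\begin{prop}\label{algebraic}
For every $m$, the subspaces $\fa_m$ and $\fb_m$ are defined over $K_i$, and are stable under pull-back by $f_i$.
\end{prop}

\begin{proof}
Let $\nabla_{j,a}=\partial_{j,a}-\partial/\partial t_{j,a}$, where $\partial_{j,a}$ acts on the coefficients of a power series. These derivations kill $\tau(\Phi)$, so the commutator with $\nabla_{j,a}$ preserves $\fs$, $\fa$ and $\fb$. For $j\neq i$, this commutator acts on $\fv_i$ by applying $\partial_{j,a}$ to the coefficients. The reduced echelon bases of $\fa_m$ and $\fb_m$ are therefore killed by all the $\partial_{j,a}$ with $j\neq i$. By Lemma \ref{descent}, their entries are meromorphic functions on some $\cU_i$. In particular they lie in $\hat K_i$.

Since $f_i$ is \'etale at the generic point of the special fibre, pull-back of vector fields gives a semilinear map $\rho\colon E_m\to E_m$ whose linearization is bijective. Extend it to $E_m\otimes M$ by means of $f^*$. By (\ref{product}), the series $\tau(f^*\Phi)$ is obtained from $\tau(\Phi)$ by applying $f^*$ to the coefficients and making, for each $j$, the invertible substitution
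\[
t_j\mapsto f_j(x_j+t_j)-f_j(x_j).
\]
These substitutions respect the separation of the variables, and on $\fv_i$ the whole operation is $\rho$. As $f^*\Phi=\Phi$, we conclude that $\rho$ preserves $\fa_m$ and $\fb_m$. Now apply Lemma \ref{algebraization}.
\end{proof}

From now on $\fa$ and $\fb$ denote the corresponding Lie algebras over $K_i$. Put
\[
\fg=\fa/\fb .
\]
This is a finite-dimensional Lie algebra over $K_i$. The operators $\nabla_{i,a}$ define the canonical connection on infinite jets, which is compatible with brackets and with \'etale pull-back. So $\fg$ carries an integrable connection $\nabla$, and $\rho$ gives a horizontal isomorphism of Lie algebras $f_i^*\fg\cong\fg$.

Let $\Theta=\mathrm{Der}(K_i/F)$, and let $\ev\colon\fa\to\Theta$ be evaluation at $t_i=0$. For $\xi,\zeta\in\fa$, a computation with the terms of degree at most one gives
\begin{equation}\label{bracket}
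[\ev\,\xi,\ev\,\zeta]=\ev\big([\xi,\zeta]+\nabla_{\ev\xi}\zeta-\nabla_{\ev\zeta}\xi\big).
\end{equation}
Hence $\cG=\ev(\fa)$ and $\cF=\ev(\fb)$ are $f_i$-invariant foliations. We have $\cF\neq\Theta$, since the elements $\sum c_a\partial_{i,a}$ of $\cF$ kill $\Phi$.

\begin{prop}\label{transitive}
We have $\cG=\Theta$.
\end{prop}

\begin{proof}
Let $e$ be the rank of $\cG$. Shrink $U$ so that $f$ is \'etale on $U$, that $\Phi$ is meromorphic on $\cJ$, and that $\cG$ comes from a subbundle of the tangent bundle of $U_i$. By Theorem \ref{hru} there is a point $\bar y\in U(k)$, fixed by an iterate $g$ of $f$, whose orbit stays in $U$. The twist $g_j$ is an automorphism of the open residue polydisc $D_j\subset\cU_j$ of the twist of $\bar y$.

We attach a vector field to $g_j$ by $p$-adic interpolation of its iterates, as in \cite{Po}. Let $R[[z]]$ be the completed local ring that defines $D_j$. The automorphism $g_j$ has finite order modulo each power of $(p,z)$, because $R/p^c$ is a union of finite rings. So, on a closed polydisc $|z|\leq\varrho$ with $|p|\leq\varrho<1$, the operator $(g_j^N)^*$ is as close to the identity as we wish for a suitable $N$. Its logarithm is then a derivation $N\xi_j$, and
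\begin{equation}\label{flow}
(g_j^N)^*=\exp(N\xi_j),\qquad\xi_j=\lim_{l\to\infty}\frac{(g_j^{Np^l})^*-1}{Np^l}.
\end{equation}
The field $\xi_j$ is independent of $N$ and $\varrho$, so it is analytic on all of $D_j$.

The maps $\pi_j$ identify the part $\cJ_{\bar y}$ of $\cJ$ above $\bar y$ with a connected open subspace of $\prod_jD_j$. This subspace is stable under $(g_0,\dots,g_r)$, and $\Phi$ is invariant on it. By (\ref{flow}), the field $\xi_0+\dots+\xi_r$ kills $\Phi$. Its Taylor expansion is thus a solution of the equations of $\fs$ over the field of meromorphic functions on $\cJ_{\bar y}$. Therefore $\xi_i$ is tangent to $\cG$ on an open subset of $D_i$, and hence on all of $D_i$.

The fixed scheme of any iterate of $f_i$ is finite over $R$, since the ample bundle $L_i$ is torsion on it. In $R[[z]]$, which has dimension $n+1$, the fixed scheme of $g_i$ is defined by $n$ equations. So $g_i$ has a fixed point $y\in D_i(\bar F)$. By the formal Frobenius theorem, there are formal coordinates $u_1,\dots,u_n$ at $y$ such that $\cG$ kills $u_{e+1},\dots,u_n$. Apply (\ref{flow}) on a polydisc containing $y$, and reduce modulo the powers of the maximal ideal of $y$. We find that $g_i^N$ fixes $u_{e+1},\dots,u_n$. Its fixed scheme is then defined at $y$ by $e$ equations. As this scheme is finite, $e=n$.
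\end{proof}

We now embed $F$ in $\C$ and extend scalars. To lighten the notation, write $(X,L,f)$ for the normalization of the complex system obtained from $(X_i,L_i,f_i)$, and $K=\C(X)$. We have a connection $\fg$ over $K$ with $f^*\fg\cong\fg$, and an $f$-equivariant surjection
\[
\ev\colon\fg\to\Theta/\cF\neq0 .
\]
By Lemma \ref{albanese}, it remains to find a lift $K'$ and a non-zero finite-dimensional subspace $H\subset H^1(K',\C)$ stable under $\Gamma$ and $f^*$.

Let $\mathcal P/K$ be a Picard--Vessiot field of $\fg$, with Galois group $G$. Let $K'$ be the algebraic closure of $K$ in $\mathcal P$; it is Galois over $K$, with group $\Gamma=G/G^\circ$. Transport $\mathcal P$ along the isomorphism $K\cong f^*K$, and form a compositum with the finite extension $K$ of $f^*K$. The result is a Picard--Vessiot field of $f^*\fg\cong\fg$. Thus $f^*$ extends to $\mathcal P$, with $\mathcal P=K\cdot f^*\mathcal P$. Since $f^*\mathcal P$ is a regular extension of $f^*K'$, the field $K\cdot f^*K'$ is algebraically closed in $\mathcal P$. So it equals $K'$, and $K'$ is a lift.

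By Lemma \ref{nilpotent} the connection $\fg$ is regular, so $G$ is the Zariski closure of its monodromy group. The same lemma shows that $G^\circ$ is nilpotent. There are two cases.

\medskip
\noindent{\it Case 1: $G$ is infinite.} Let $\mu$ be the monodromy representation of $\fg$ on a small open subset $U'\subset X'$. Its image lies in $G^\circ$ and does not change when $U'$ shrinks. It is an infinite, finitely generated nilpotent group, so it has $\Z$ as a quotient. Let $H$ be the space of classes in $H^1(U',\C)$ that vanish on $\ker\mu$. It is non-zero and independent of $U'$. The connection is isomorphic to its pull-backs by $f'$ and by the elements of $\Gamma$. These maps therefore send $\ker\mu$ into $\ker\mu$, and so they preserve $H$.

\medskip
\noindent{\it Case 2: $G$ is finite.} Then $\fg\otimes K'=\fg^\nabla\otimes_\C K'$, where $\fg^\nabla$ is the complex Lie algebra of horizontal sections. Both $\rho$ and $\Gamma$ act on $\fg^\nabla$ by automorphisms. The kernel of $\ev$ is $\rho$-stable. By Lemma \ref{nolinear}(a), it equals $\fh\otimes K'$ for a subspace $\fh\subset\fg^\nabla$.

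Let $\xi,\zeta\in\fg^\nabla$, and let $v,w$ be any rational vector fields on $X'$ that lift $\ev\,\xi$ and $\ev\,\zeta$. Formula (\ref{bracket}) gives
\begin{equation}\label{mc}
[v,w]\equiv\ev[\xi,\zeta]\pmod\cF .
\end{equation}
Taking $v=0$, we see that $\fh$ is an ideal. Put $\fn=\fg^\nabla/\fh\neq0$. Each $\lambda\in\fn^*$ defines a rational $1$-form
\[
\omega_\lambda\colon\ \Theta\otimes K'\to(\Theta/\cF)\otimes K'\cong\fn\otimes K'\xrightarrow{\ \lambda\ }K'.
\]
The map $\lambda\mapsto\omega_\lambda$ is injective, and $f^*\omega_\lambda=\omega_{\lambda\circ\rho^{-1}}$. By Lemma \ref{nolinear}(b), $\rho$ does not have the eigenvalue $1$ on $\fn$. Every automorphism of a non-zero semisimple Lie algebra has this eigenvalue \cite{BM}. Hence $\fn$ is solvable, and $\fn\neq[\fn,\fn]$.

By (\ref{mc}) we have $d\omega_\lambda(v,w)=-\lambda([\xi,\zeta])$, and the fields $v$ of this kind span $\Theta\otimes K'$. So the $\omega_\lambda$ with $\lambda([\fn,\fn])=0$ form a non-zero space $H$ of closed forms, stable under $\Gamma$ and $f^*$. The functions $h\in K'$ with $dh\in H$ form a finite-dimensional $f^*$-stable space containing $1$. By Lemma \ref{nolinear}(a) they are constant. Thus $H$ injects into the algebraic de Rham cohomology of $K'$, which is $H^1(K',\C)$.

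\medskip
In both cases Lemma \ref{albanese} applies, and Theorem \ref{local} is proved. \qed

\begin{proof}[Proof of Corollary \ref{critical}]
Suppose that there is a non-constant $\delta$-invariant. After a twist and an embedding in $\C$, the proof above gives a lift $X'\to\PP^n$ and a map $a\colon X'\dra A$ as in Lemma \ref{albanese}. Let $B$ be the finite set of prime divisors of $\PP^n$ which are branch divisors of $X'$, or lie under a divisor along which $a$ is undefined. It is not empty. Otherwise $X'=\PP^n$ and $a$ is defined in codimension one, so that $a$ is zero on $H^1$.

The cover $X'$ is its own normalized pull-back under $f$. Also, $a$ is defined along a divisor $D'$ if and only if it is defined along $f'(D')$, because $g$ is finite. It follows that $f(B)\subset B$. It also follows that $D\in B$ whenever $f(D)\in B$ and $f$ is unramified along $D$. If no critical component mapped into $B$, the divisor $Z=\sum_{D\in B}D$ would thus satisfy $f^*Z\leq Z$, contrary to (\ref{degree}). So some critical component maps into $B$, and it is preperiodic.
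\end{proof}

\subsection{Construction of invariants}
It remains to prove the implication (3)$\Rightarrow$(2) of Theorem \ref{main}, since (2)$\Rightarrow$(1) is trivial. We use a form of Buium's $\delta$-characters \cite{Bu1}.

A flat factor $(A,\Gamma,g,\pi)$ is defined over a number field. At almost all primes it therefore extends to $W(\FF_{p^s})\subset R$, for some $s$, with the following properties:
\begin{itemize}
\item $A$ is an extension of an abelian scheme by a torus, and $g$ is \'etale;
\item $\Gamma$ acts freely on an affine open subset $A^\circ$ that meets the special fibre;
\item $\pi$ is a smooth morphism to $A^\circ/\Gamma$ near $\eta$.
\end{itemize}
Let $d=\dim A$. Choose a monic polynomial $Q=\sum_{l=0}^ec_lT^l\in\Z[T]$ which kills the Frobenius endomorphism of the special fibre of $A$. Multiplying it by $T-1$, we may assume that $Q(1)=0$. Put $r=s(d+e)$.

The twist of $A$ by $\phi^s$ is $A$ itself. So, for $0\leq j\leq d$, we can use the group law to form the map $\sum_lc_l\pi_{s(j+l)}\colon J^r(A)\to\hat A$. It is zero modulo $p$. The formal logarithm then defines a vector of $\delta$-functions
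\[
\Psi_j=\log\Big(\sum_lc_l\pi_{s(j+l)}\Big)\in\Lie(A)\otimes\cO(J^r(A)).
\]
Let $h$ be $g$ or an element of $\Gamma$. It is a homomorphism $\alpha$ followed by a translation, both defined over $W(\FF_{p^s})$. By (\ref{product}), and since $\sum c_l=0$, we have $h^*\Psi_j=d\alpha(\Psi_j)$. Hence the $\delta$-functions
\[
\Delta_0=\det(\Psi_0,\dots,\Psi_{d-1})^{|\Gamma|},\qquad\Delta_1=\det(\Psi_1,\dots,\Psi_d)^{|\Gamma|}
\]
are $\Gamma$-invariant, and $g^*$ multiplies both by the same unit.

Since $Q$ is monic, the differential of $\Psi_j$ in the variables $x_{s(j+e)}$ is invertible, and $\Psi_j$ involves no later variables. So $(\Psi_0,\dots,\Psi_d)$ is a submersion on the generic fibre. In particular $\Delta_0\neq0$, and $\Delta_1/\Delta_0$ is not constant.

The map $J^r(A^\circ)\to J^r(A^\circ/\Gamma)$ is a $\Gamma$-torsor, so $\Delta_0$ and $\Delta_1$ descend to $A^\circ/\Gamma$. As $J^r(\pi)$ is smooth, $\pi^*(\Delta_1/\Delta_0)$ is a non-constant $\delta$-invariant of $f$. This proves Theorem \ref{main}. \qed

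\begin{rem}
The polarization cannot simply be dropped. The map $x\mapsto x+1$ has the $\delta$-invariant $\phi(x)-x$ and no flat factor. We make no claim about non-polarized maps or about multivalued correspondences.
\end{rem}

\end{document}
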